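\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\ve{\varepsilon}
\def\GL{\mathrm{GL}}
\def\St{\mathrm{St}}
\def\diag{\mathrm{diag}}
\title{\bf Asymptotic Solutions of Contiguous Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
For an arbitrary compatible system of linear recurrences in several variables
with rational coefficients we construct fundamental solutions with complete
asymptotic expansions, uniformly around every real direction outside an
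algebraic hypersurface. This extends the Birkhoff--Trjitzinsky theorem to
several variables. The directions fall into finitely many chambers, on each of
which the connection constants are independent of the direction. As consequences
we establish the Stokes phenomenon conjectured for conservative matrix fields
and obtain the asymptotics of the coefficients of every D-finite power series
in almost all directions.
\end{abstract}

\section{Introduction}\label{sec:intro}

A linear recurrence with rational coefficients has a basis of solutions whose
asymptotic expansions are built from factorials, exponentials, powers and
logarithms. This theorem of Birkhoff and Trjitzinsky \cite{BT} completed the
work of Poincar\'e and Perron; see Wimp and Zeilberger \cite{WZ} for its use and
Immink \cite{Immink} for a modern treatment. Most special functions depend on
several parameters and satisfy a recurrence in each of them. In matrix form
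these contiguous relations read
\begin{equation}\label{eqn:sys}
y(n+e_i)=A_i(n)\,y(n),\qquad n\in\Z^d,\quad i=1,\dots,d,
\end{equation}
where $e_1,\dots,e_d$ are the unit vectors and the matrices
$A_i\in\GL_r(\C(x))$, $x=(x_1,\dots,x_d)$, satisfy
\begin{equation}\label{eqn:cpb}
A_i(x+e_j)\,A_j(x)=A_j(x+e_i)\,A_i(x).
\end{equation}
We call \eqref{eqn:sys} a {\sl contiguous system}. Multiplication along a
lattice path gives, for each $w\in\Z^d$, a {\sl connection matrix} $A(x;w)$ with
$y(n+w)=A(n;w)\,y(n)$.

On a single lattice line the system is an ordinary recurrence. Aomoto
\cite{Aomoto} constructed solutions with prescribed behavior along one generic
lattice direction. Praagman \cite{Praagman2} studied the formal decomposition of
commuting partial difference operators, and Leinartas, Passare and Tsikh
\cite{LPT} gave multidimensional versions of Poincar\'e's theorem on ratios.
Expansions that are uniform in the direction usually come from the saddle point
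method, which needs an integral or series representation and geometric
hypotheses on it; see \cite{PWM} for generating functions and \cite{EI2} for
${}_3F_2(1)$. We know of no theorem that relates the different directions for a
general system.

This question has become a concrete one in the work of Weinbaum {\sl et al.}
\cite{W}. Following David \cite{David}, they call the family
$\cM_w(x)={}^t\!A(x;w)$ a {\sl conservative matrix field}, and they use it to
produce rational approximations. For suitable fields, and for one direction
$v\in\Z^d$ at a time, they deduce from the theorem of Benzaid and Lutz \cite{BL}
a factorization
\begin{equation}\label{eqn:factor}
\cM_{Nv}(x)=B\,\diag(\Lambda_a^N N^{\gamma_a})\,(I+o(1))\,A,
\qquad N\to\infty,
\end{equation}
in which $B$ carries the Ap\'ery limits. Their experiments show a Stokes
phenomenon as $v$ varies. They formulate it as a conjecture on the structure of
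\eqref{eqn:factor} and liken it to an asymptotic simultaneous diagonalization.
We take the problem in the following form: {\sl show that almost all directions
fall into finitely many open cones, on each of which $B$ can be chosen
independently of $v$, and find how neighboring cones are related}. We solve it
for every contiguous system, including those for which \eqref{eqn:factor} itself
fails.

Our starting point is an idea of Ebisu and Iwasaki \cite[\S4]{EI}, which goes
back to Iwasaki \cite{Iwasaki}. After a suitable twist, the top homogeneous
parts of the contiguous matrices of ${}_3F_2(1)$ commute, so they can be
diagonalized together. Ebisu and Iwasaki use this to prove a linear
independence; a similar degeneration for Euler integrals appears in \cite{MT}.
We show that such principal parts exist for every system. We then lift their
diagonalization, first to all formal orders and then to actual solutions.

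To state the results we need some terms. A {\sl cone} is a subset of
$\R^d\setminus\{0\}$ invariant under positive dilations. Let $U$ be an open
cone. Estimates {\sl on $U$} are meant as $|x|\to\infty$, uniformly on every
closed subcone. A {\sl solution on $U$} is a vector or matrix function that is
defined and satisfies \eqref{eqn:sys} at all sufficiently large lattice points
of each closed subcone. A translate $c+\Z^d$ of the lattice is covered by
replacing $x$ with $c+x$. The system is {\sl regular} on $U$ if the entries of
all $A_i^{\pm1}$ have denominators whose top homogeneous parts have no zero on
$U$.

Let $\cR(U)$ be the ring of formal series $\hat f=\sum f_\nu$, where $\nu$ is
bounded above and runs over $\frac1p\Z$ for some $p$. Here $f_\nu$ is a
complex-valued analytic function on $U$, algebraic over $\C(x)$ and homogeneous
of degree $\nu$. We write $f\sim\hat f$ if
$f-\sum_{\nu>-N}f_\nu=O(|x|^{-N})$ on $U$ for all $N$, and call $f$ {\sl flat}
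if $f\sim0$.

Suppose that $U$ is connected and the system is regular on it. A {\sl formal
fundamental solution} on $U$ consists of $\hat T\in\GL_r(\cR(U))$ and a block
diagonal matrix
\begin{equation}\label{eqn:Psi}
\Psi=\bigoplus_a e^{\Phi_a}G_a,\qquad
\Phi_a=\sum_{i=1}^d x_i\,(\log\lambda_{a,i}-m_{a,i})+q_a,
\end{equation}
with the following properties, all functions being analytic on $U$.
\begin{itemize}
\item $\lambda_{a,i}$ is a nowhere vanishing algebraic function, homogeneous of
degree $m_{a,i}\in\mathbb{Q}$, and the form $\sum_i\log\lambda_{a,i}\,dx_i$ is
closed.
\item $q_a$ is a finite sum of homogeneous algebraic functions with degrees in
$(0,1)$.
\item $G_a$ is an invertible matrix with $\partial_iG_a=\Omega_{a,i}G_a$, where
$\Omega_{a,i}$ is algebraic and homogeneous of degree $-1$.
\item When the shifts are expanded by Taylor's formula, one has over $\cR(U)$
\begin{equation}\label{eqn:formal}
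A_i(x)\,\hat T(x)=\hat T(x+e_i)\,\Psi(x+e_i)\,\Psi(x)^{-1}.
\end{equation}
\end{itemize}
Since $G_a(sx)$ solves the same differential system as $G_a(x)$, we have
$G_a(sx)=G_a(x)\,s^{\Gamma_a}$ for $s>0$, with a constant matrix $\Gamma_a$. In
particular $G_a^{\pm1}$ has polynomial growth. A matrix solution $Y$ is called
{\sl asymptotic} on an open cone $V\subset U$ if $Y\Psi^{-1}\sim\hat T$ on $V$.

Put $h_a:=\mathrm{Re}\,\Phi_a$ and $\ell_a:=\sum_i m_{a,i}x_i$. Then
$h_a-\ell_a\log|x|$ is a finite sum of homogeneous functions with degrees in
$(0,1]$. The {\sl leading term} $\psi_{ab}$ of $h_a-h_b$ is $\ell_a-\ell_b$ if
this is not zero. Otherwise it is the homogeneous component of $h_a-h_b$ of
highest degree, with $\psi_{ab}=0$ if $h_a=h_b$. The zero sets of the nonzero
$\psi_{ab}$ are the {\sl walls}, and the components of their complement in $U$
are the {\sl chambers}. We let $\St(V)$ be the set of constant matrices $C$ such
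that the $(a,b)$ block of $C-I$ vanishes unless $\psi_{ab}<0$ throughout $V$.

\begin{theorem}\label{thm:main}
For every contiguous system there is a closed semialgebraic cone $\Sigma$ of
dimension less than $d$ such that the following assertions hold on each of the
finitely many components $U$ of its complement.
\begin{enumerate}
\item The system is regular on $U$ and has a formal fundamental solution there.
\item Every $\xi\in U$, on a wall or not, has a conic neighborhood that carries
an asymptotic solution.
\item The walls are smooth and the chambers are finite in number. If $Y$ is an
invertible solution on a chamber $W$, then there is a constant matrix $C$ such
that $YC$ is asymptotic on the whole of $W$.
\item The matrix $C$ is unique up to right multiplication by the unipotent group
$\St(W)$. If $Y$ is an invertible solution on $U$, then chambers with a common
boundary point in $U$ admit a common $C$.
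\end{enumerate}
\end{theorem}

The chambers can be made explicit for a {\sl balanced} system, by which we mean
that the limits $B_i(x):=\lim_{t\to\infty}A_i(tx)$ exist in $\GL_r(\C(x))$. They
commute by \eqref{eqn:cpb}. Let $\lambda_a=(\lambda_{a,1},\dots,\lambda_{a,d})$,
$a=1,\dots,r$, be their joint eigenvalues, counted with multiplicity, and put
\[
\Lambda_a(n):=\prod_i\lambda_{a,i}(n)^{n_i},\qquad
\chi_a(x):=\sum_i x_i\log|\lambda_{a,i}(x)|.
\]

\begin{theorem}\label{thm:balanced}
Let a balanced system be regular on a connected open cone $W$, and let $Y$ be an
invertible solution on $W$. In {\rm(1)} and {\rm(2)} number the eigenvalues so
that $\chi_1\le\dots\le\chi_r$ at each point.
\begin{enumerate}
\item Suppose $\chi_k<\chi_{k+1}$ on $W$. Let $F(n)$ be the span of the right
singular vectors of $Y(n)$ for its $k$ smallest singular values. Then $F(n)$
tends on $W$ to one fixed subspace, with error at most
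$\exp\{\chi_k(n)-\chi_{k+1}(n)+o(|n|)\}$.
\item Suppose $\chi_1<\dots<\chi_r$ on $W$. Then there are a constant matrix $C$,
constants $\gamma_a$, and an analytic map $P:W\to\GL_r(\C)$, homogeneous of
degree zero, such that on $W$
\begin{equation}\label{eqn:balanced}
Y(n)\,C=P(n)\,(I+O(1/|n|))\,\diag\bigl(\Lambda_a(n)\,|n|^{\gamma_a}\bigr).
\end{equation}
\item If the $r$ vectors $(|\lambda_{a,1}(\xi)|,\dots,|\lambda_{a,d}(\xi)|)$ are
distinct at $\xi\in W$, then \eqref{eqn:balanced} holds on a conic neighborhood
of $\xi$, with the $\lambda_a$ numbered as analytic branches, even if some of
the numbers $\chi_a(\xi)$ coincide.
\end{enumerate}
\end{theorem}

Suppose that $\cM_n(x)$ is defined and invertible at the large lattice points of
$W$, and take $Y(n)={}^t\cM_n(x)$ and $n=Nv$. Then assertion (2) is the
factorization \eqref{eqn:factor}, with $B={}^tC^{-1}$ and the exponents
$\gamma_a$ independent of $v\in W$. Assertion (3) says that crossing a wall at
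such a point $\xi$ only changes the order of dominance of the columns of $B$.
Theorem \ref{thm:main} is the corresponding statement for an arbitrary field.

\begin{corollary}\label{cor:array}
Suppose that $f:\Z^d\to\C$ satisfies, for each $i$, a nontrivial linear
recurrence in the direction $e_i$ with coefficients in $\C[n_1,\dots,n_d]$. Then
there are finitely many open cones, covering almost all directions, on each of
which either $f$ vanishes at all large points or
\begin{equation}\label{eqn:array}
f(n)\sim\sum_{a\in J}e^{\Phi_a(n)}\,\hat u_a(n)\,G_a(n)\,c_a.
\end{equation}
Here the $\Phi_a$ and $G_a$ are as in \eqref{eqn:Psi}, the $\Phi_a$ with $a\in J$
have a common real part $h$, the $\hat u_a$ are rows of formal series, and the
$c_a$ are constant columns. Truncating the series far enough leaves an error
$O(|n|^{-N}e^{h(n)})$ for any given $N$. Moreover there is a finite set
$K\subset\Z^d$ such that
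$\log\max_{w\in K}|f(n+w)|=h(n)+O(\log|n|)$ on the cone.
\end{corollary}

The coefficients of a D-finite power series satisfy the hypothesis
\cite{Lipshitz,Zeilberger}. Thus the corollary covers all rational and algebraic
generating functions, with no condition on their singularities.

\section{Principal Parts}\label{sec:pp}

Put $t:=x_1$ and $k:=\C(x_2/x_1,\dots,x_d/x_1)$. Let $\cK\supset\C(x)$ be the
union of the fields $k'((t^{-1/p}))$, over all finite extensions $k'$ of $k$ and
all $p\ge1$. An element of $k't^\nu$ is {\sl homogeneous} of degree $\nu$. The
{\sl degree} of a series or a matrix is the largest degree occurring in it, and
its {\sl principal part} is the component of that degree. In this section and
the next, $o(1)$ denotes any series or matrix of negative degree. Every infinite
process will take place in a single complete field $k'((t^{-1/p}))$.

The derivation $\partial_i$ lowers degrees by one, so $S_i:=\exp\partial_i$ is an
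automorphism of $\cK$. It extends the shift $x\mapsto x+e_i$ and does not change
principal parts. The Euler operator $\theta:=\sum x_i\partial_i$ acts as
$t\,d/dt$ and kills $k'$.

On the space $M$ of row vectors in $\cK^r$ define $\tau_i(u):=S_i(u)A_i$. These
maps are bijective and semilinear, and they commute by \eqref{eqn:cpb}. We write
a basis as a column $P$ of vectors, and say that $\tau_i$ has matrix $C$ if
$\tau_iP=CP$. In the basis $HP$ the matrix is $S_i(H)\,C\,H^{-1}$.

\begin{lemma}\label{lem:compare}
Let $C=\lambda(I+o(1))$ and $C'=\lambda'(I+o(1))$, where $\lambda\ne\lambda'$ are
nonzero and homogeneous. If $CX=S_i(X)\,C'$, then $X=0$.
\end{lemma}
\begin{proof}
The principal part $X_0$ of a nonzero $X$ would satisfy
$\lambda X_0=\lambda'X_0$.
\end{proof}

The next lemma supplies, for any system, the twist that is found by inspection
in \cite{EI}. Its proof adapts the classical shearing and splitting steps; see
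\cite{Praagman1} for one variable.

\begin{lemma}\label{lem:one}
A finite-dimensional $\cK$-space with a bijective $S_i$-semilinear map $\tau$ is
a direct sum of stable subspaces, indexed by distinct nonzero homogeneous
elements $\lambda$, on each of which $\tau$ has the matrix $\lambda(I+o(1))$ in
some basis.
\end{lemma}
\begin{proof}
We first find a basis in which the principal part is not nilpotent. Take
$u\neq0$ and the first relation
$\tau^\rho u=\sum_{l<\rho}c_l\,\tau^lu$. Here $c_0\ne0$ because $\tau$ is
bijective. Repeating this in the quotient, we get a block triangular matrix with
companion matrices on the diagonal. Let $m$ be the maximum of
$(\deg c_l)/(\rho-l)$ over all blocks. Replace each vector $\tau^lu$ by
$t^{-lm}\tau^lu$, and then multiply the vectors of the $j$-th block by $t^{-jN}$
with $N$ large. The matrix becomes $t^m(C_0+o(1))$, where $C_0$ has degree zero
and is a direct sum of companion matrices. By the choice of $m$ one of these has
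a nonzero last row, so $C_0$ is not nilpotent.

Suppose that $C_0$ has at least two eigenvalues. A change of basis of degree zero
makes it block diagonal, with two blocks having disjoint spectra. A change of
basis $I+H$, with $H$ homogeneous of degree $\nu<0$, adds $t^m(HC_0-C_0H)$ to the
component of degree $m+\nu$ and leaves the higher ones alone. The map
$H\mapsto HC_0-C_0H$ is bijective on off-diagonal blocks. So we can remove these
blocks degree by degree, and conclude by induction on the dimension.

Suppose that $C_0$ has a single eigenvalue, necessarily nonzero. Make $C_0$ upper
triangular and apply the change of basis
$\diag(t^{\ve},t^{2\ve},\dots)$ with a small rational $\ve>0$. The matrix takes
the form $\lambda(I+o(1))$. Finally collect the summands with equal $\lambda$.
\end{proof}

\begin{proposition}\label{prop:pp}
There is a decomposition $M=\bigoplus M_\lambda$ into subspaces stable under all
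$\tau_i$, indexed by distinct vectors $\lambda=(\lambda_1,\dots,\lambda_d)$ of
nonzero homogeneous elements, with the following properties.
\begin{enumerate}
\item For each $i$ there is a basis of $M_\lambda$ in which $\tau_i$ has the
matrix $\lambda_i(I+o(1))$.
\item $\partial_j\log\lambda_i=\partial_i\log\lambda_j$ for all $i,j$.
\end{enumerate}
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:one} to $\tau_1$, with resulting matrix $C$. The matrix $X$
of $\tau_j$ satisfies $S_j(C)X=S_1(X)C$, so it is block diagonal by Lemma
\ref{lem:compare}. Now apply Lemma \ref{lem:one} to $\tau_2$ on each summand, and
so on. Property (1) for an earlier index $i$ passes to a stable subspace: apply
Lemma \ref{lem:one} to $\tau_i$ on that subspace, and Lemma \ref{lem:compare} to
the inclusion.

Let $\rho=\dim M_\lambda$, and let $\delta_i$ be the determinant of the matrix of
$\tau_i$ in one fixed basis of $M_\lambda$. A change of basis does not affect its
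principal part, which is therefore $\lambda_i^\rho$. Since the $\tau_i$ commute,
$S_j(\delta_i)/\delta_i=S_i(\delta_j)/\delta_j$. The components of degree $-1$ in
this equation give (2).
\end{proof}

Put $m_i:=\deg\lambda_i$ and $\phi:=\sum_ix_i(\log\lambda_i-m_i)$, for any local
branches. Property (2) and Euler's identity give $\partial_i\phi=\log\lambda_i$.
Hence $e^{\phi(x+e_i)-\phi(x)}$ has the expansion
\begin{equation}\label{eqn:mu}
\mu_i:=\lambda_i\exp\Bigl(\sum_{l\ge2}\frac{\partial_i^{\,l-1}\log\lambda_i}{l!}
\Bigr)=\lambda_i(1+o(1))\in\cK.
\end{equation}
Both $S_j(\mu_i)\mu_j$ and $S_i(\mu_j)\mu_i$ are the expansion of
$e^{\phi(x+e_i+e_j)-\phi(x)}$. So the maps $\mu_i^{-1}\tau_i$ commute on
$M_\lambda$.

\section{Formal Solutions}\label{sec:formal}

Once the principal parts are divided out, the shifts are close to the identity
and we can take their logarithms. This device is familiar from the confluence of
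difference equations; see for example \cite{Pulita}.

\begin{lemma}\label{lem:log}
The operators $\nabla_i:=\log(\mu_i^{-1}\tau_i)$ are well defined on $M_\lambda$
and commute. They satisfy $\exp\nabla_i=\mu_i^{-1}\tau_i$ and
\[
\nabla_i(fu)=\partial_i(f)\,u+f\,\nabla_iu,\qquad
\lim_{l\to\infty}\nabla_i^{\,l}u=0\qquad(f\in\cK,\ u\in M_\lambda).
\]
\end{lemma}
\begin{proof}
In the $i$-th basis of Proposition \ref{prop:pp}, the operator
$D_i:=\mu_i^{-1}\tau_i-1$ lowers the degree of every coordinate vector by at
least a fixed positive amount. Convergence does not depend on the basis. So power
series in $D_i$ define continuous operators, and all claims follow except the
Leibniz rule. For every integer $s\ge0$ we have
\[
(1+D_i)^s(fu)=\exp(s\partial_i)(f)\cdot(1+D_i)^su.
\]
Each homogeneous component of either side is a polynomial in $s$. Comparing the
coefficients of $s$ gives the rule.
\end{proof}

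We use the theorem of Hukuhara, Turrittin and Levelt \cite{Levelt} in the
following form. Let $k'$ be a field of characteristic zero, and consider a
connection for $\theta=t\,d/dt$ on a finite-dimensional space over
$k'((t^{-1/p}))$. After enlarging $k'$ by a finite extension and increasing $p$,
it has a block diagonal matrix with blocks $\theta(q)I+R_q$. Here the $q$ are
distinct polynomials in $t^{1/p}$ over $k'$ without constant term, and $R_q$ has
entries in $k'$. Multiplying generalized eigenvectors by powers of $t$, we may
assume that no two eigenvalues of $R_q$ differ by a nonzero rational number.

\begin{lemma}\label{lem:normal}
There is a basis of $M_\lambda$ in which every $\nabla_i$ has a block diagonal
matrix with blocks $\partial_i(q)I+\Omega_{q,i}$. Here $\deg q<1$, the matrix
$\Omega_{q,i}$ is homogeneous of degree $-1$, $\sum_ix_i\Omega_{q,i}=R_q$, and the
system $\partial_iG=\Omega_{q,i}G$ is integrable.
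\end{lemma}
\begin{proof}
Apply the quoted theorem to $\sum x_i\nabla_i$. Let $N_i$ be the matrix of
$\nabla_i$ in the resulting basis, and put $N:=\sum x_iN_i$. Commutativity reads
$\partial_jN_i+N_iN_j=\partial_iN_j+N_jN_i$. Multiplying by $x_j$ and summing over
$j$, we get
\[
(\theta+1)N_i+N_iN-NN_i=\partial_iN.
\]
Let $X$ be the $(q,q')$ block of $N_i$ with $q\ne q'$. Then
$\theta(q'-q)X$ has degree at most $\deg X$, which forces $X=0$. Write a diagonal
block as $\partial_i(q)I+X$. Then $(\theta+1)X+XR_q-R_qX=\partial_iR_q$, and the
right side is homogeneous of degree $-1$. By the condition on the eigenvalues,
all components of $X$ of other degrees vanish. Integrability is the commutativity
relation on a block.

If $\deg\partial_iq\ge0$, then $\nabla_i^{\,l}u$ does not tend to zero for a basis
vector $u$ of that block. This contradicts Lemma \ref{lem:log}. Hence
$\deg q=\deg\theta(q)<1$.
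\end{proof}

Let $a$ run over the pairs $(\lambda,q)$ that occur, and put $\Phi_a:=\phi+q$. Let
$G_a$ be a local invertible solution of $\partial_iG_a=\Omega_{a,i}G_a$. The matrix
of $\nabla_i^{\,l}$ on the block $a$ is $\partial_i^{\,l}(e^qG_a)\,(e^qG_a)^{-1}$,
because both obey the same recursion in $l$. So by Lemma \ref{lem:log} the matrix
of $\tau_i$ on this block is
\begin{equation}\label{eqn:C}
C_{a,i}=\kappa_{a,i}\sum_{l\ge0}\frac{(\partial_i^{\,l}G_a)\,G_a^{-1}}{l!}
=\kappa_{a,i}\,(I+\Omega_{a,i}+\cdots),\qquad
\kappa_{a,i}:=\mu_i\,e^{S_i(q)-q}.
\end{equation}
The $l$-th term of the sum is homogeneous of degree $-l$. Thus
$C_i:=\bigoplus_aC_{a,i}$ is the Taylor expansion of $\Psi(x+e_i)\Psi(x)^{-1}$.
Let $\hat T$ be the inverse of the matrix whose rows are all our basis vectors.
Then $A_i\hat T=S_i(\hat T)\,C_i$, which is \eqref{eqn:formal}.

The series $\hat T$ has infinitely many terms, and we must confine their poles.
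Fix $k'$ and $p$ over which all the data are defined. Let $Z\subset\C^d$ be a
homogeneous algebraic hypersurface that contains $\{x_1=0\}$ and outside which
$k'$ is unramified. Let $\cR_Z$ be the ring of those series in $k'((t^{-1/p}))$
all of whose components have holomorphic branches outside $Z$. It is stable under
$\partial_i$ and $S_i$. Any given nonzero homogeneous element becomes a unit of
$\cR_Z$ when $Z$ is enlarged.

\begin{lemma}\label{lem:poles}
If $Z$ is large enough, then $\hat T\in\GL_r(\cR_Z)$.
\end{lemma}
\begin{proof}
Write $\hat T=T_0(I+H)$, where $T_0$ is a finite truncation of $\hat T$, and put
$I+E_i:=C_i^{-1}S_i(T_0)^{-1}A_iT_0$. Truncate so late that $\deg H<0$ and
$\deg E_i\le-2$. Enlarge $Z$ so that $T_0$, $A_i$ and $C_i$ lie in
$\GL_r(\cR_Z)$ and the $\Omega_{a,i}$ have entries in $\cR_Z$. We have
\begin{equation}\label{eqn:H}
\cD_i(H):=C_i^{-1}S_i(H)\,C_i-H=E_i+E_iH.
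\end{equation}
We determine the principal part of $\cD_i$ on each block, using \eqref{eqn:C}.

Let $a\ne b$. If the vectors $\lambda$ of $a$ and $b$ differ, choose $i$ with
$\lambda_{a,i}\ne\lambda_{b,i}$. Otherwise choose $i$ with
$\deg\partial_i(q_b-q_a)>-1$. In both cases the principal part $g_{ab}$ of
$\kappa_{b,i}/\kappa_{a,i}-1$ has degree greater than $-1$, and on the $(a,b)$
block $\cD_i$ is multiplication by $g_{ab}$ up to terms of lower degree. Enlarge
$Z$ so that all $g_{ab}$ are units.

On the $(a,a)$ block, $\sum x_i\cD_i$ sends a homogeneous $X$ of degree $\nu<0$ to
$\nu X+XR_a-R_aX$ plus terms of lower degree. The eigenvalues of
$R_a=G_a\Gamma_aG_a^{-1}$ are constant, and $\nu$ is not a difference of two of
them. So this linear map has a nonzero constant determinant.

Now suppose that the components of $H$ of degree greater than $\nu$ have entries
in $\cR_Z$, and let $H'$ be the sum of the others. By \eqref{eqn:H}, the matrix
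$\cD_i(H')-E_iH'$ has entries in $\cR_Z$, and $\deg E_iH'\le\nu-2$. The two
preceding paragraphs show that the component of degree $\nu$ has entries in
$\cR_Z$ too. By induction so does $H$, and $I+H$ is invertible over $\cR_Z$.
\end{proof}

Given a formal fundamental solution on $U$, call $\xi\in U$ {\sl critical} if
$d\psi_{ab}(\xi)=0$ for some nonzero $\psi_{ab}$.

\begin{proposition}\label{prop:formal}
There is a closed semialgebraic cone $\Sigma$ of dimension less than $d$ such
that on each component of its complement the system is regular and has a formal
fundamental solution without critical points.
\end{proposition}
\begin{proof}
Enlarge $Z$ so that the system is regular off $Z$ and all $\lambda_{a,i}^{\pm1}$
and $q_a$ lie in $\cR_Z$. Triangulate the unit sphere semialgebraically and
compatibly with $Z$ \cite{BCR}. The cone over an open simplex of top dimension is
simply connected and avoids $Z$. On it we can choose branches of the algebraic
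functions, of the logarithms and of the $G_a$, and we obtain a formal fundamental
solution.

A nonzero linear $\psi_{ab}=\ell_a-\ell_b$ has no critical points. In the other
cases, either $\psi_{ab}$ has degree one and
$\partial_i\psi_{ab}=\log|\lambda_{a,i}/\lambda_{b,i}|$, or $\psi_{ab}$ is the real
part of an algebraic function. So the critical set is semialgebraic. It is nowhere
dense, since a nonzero homogeneous analytic function of positive degree is not
constant. Let $\Sigma$ be the union of these critical sets and the cones over the
lower-dimensional simplices.
\end{proof}

\section{Summation on an Orthant}\label{sec:orthant}

The analytic step is a version in $d$ variables of the discrete Levinson theorem
of Benzaid and Lutz \cite{BL}. Different components are summed along different
paths, and compatibility is then used to show that the result solves all $d$
equations. In this section $|n|:=n_1+\dots+n_d$, and $O_L$ is the set of
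$n\in\Z^d$ with all $n_i\ge L$. A function on $O_L$ is flat if it is
$O(|n|^{-N})$ for all $N$.

\begin{proposition}\label{prop:orthant}
Let $h_1=0,h_2,\dots,h_r$ be real functions and $E_1,\dots,E_d$ matrix functions on
some $O_{L_0}$, such that the matrices $I+E_i$ satisfy \eqref{eqn:cpb}. Assume
that $h_b(n+e_i)-h_b(n)=O(\log|n|)$ and that $e^{h_b-h_c}(E_i)_{bc}$ is flat for
all $i,b,c$. Assume also that each index $b$ is of one of two types:
\begin{itemize}
\item[{\rm(I)}] for some $j=j(b)$ one has $h_b(n+e_j)\ge h_b(n)$ for all $n$;
\item[{\rm(II)}] for some $\kappa>0$ and $0<\nu\le1$ one has
$h_b(n+e_j)-h_b(n)\le-\kappa|n|^{\nu-1}$ for all $j$ and $n$.
\end{itemize}
Then for large $L$ the system $X(n+e_i)=(I+E_i(n))X(n)$ has a vector solution on
$O_L$ such that $e^{h_b}(X_b-\delta_{b1})$ is flat for every $b$.
\end{proposition}
\begin{proof}
For $X\in\C^r$ put $\|X\|_n:=\max_be^{h_b(n)}|X_b|$. Let $\ve(n)$ be the largest of
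the operator norms of the matrices $E_i(n)$ and $E_i(n+e_j)$ for $\|\cdot\|_n$.
This function is flat. Choose $L$ with $\sum_{n\in O_L}\ve(n)\le1/4$.

Join the corner $(L,\dots,L)$ to $n\in O_L$ by the path $\pi(n)$ that raises the
first coordinate, then the second, and so on. These paths form a tree. The edge
$(m,i)$ from $m$ to $m+e_i$ belongs to it exactly when $m_l=L$ for all $l>i$. For
vector functions $f_1,\dots,f_d$ define
\[
(\cI f)_b(n):=
\begin{cases}
-\sum_{l\ge0}f_{j,b}(n+le_j),\quad j=j(b), & b\text{ of type (I)},\\[1mm]
\phantom{-}\sum_{(m,i)\in\pi(n)}f_{i,b}(m), & b\text{ of type (II)}.
\end{cases}
\]
In both sums every point $m$ occurs at most once and satisfies $h_b(n)\le h_b(m)$.
Hence, with $\delta:={}^t(1,0,\dots,0)$, the map
\[
X\longmapsto\delta+\cI(E_1X,\dots,E_dX)
\]
is a contraction for the norm $\sup_n\|X(n)\|_n$. Let $X$ be its fixed point.

The function $\|X(n)-\delta\|_n$ is flat. Indeed, the terms with $|m|\ge|n|/2$
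contribute a tail of the series $\sum\ve(m)$. Other terms occur only in type (II),
and for them $h_b(n)-h_b(m)\le-\kappa|n|^\nu/2$.

It remains to show that the defects
\[
\eta_i(n):=X(n+e_i)-(I+E_i(n))\,X(n)
\]
vanish. The functions $\|\eta_i(n)\|_n$ are flat; let $\|\eta\|$ be their supremum
over $i$ and $n$. By construction $\eta_{j(b),b}=0$ for $b$ of type (I), and
$\eta_{i,b}(m)=0$ on all edges of the tree for $b$ of type (II). Computing
$X(n+e_i+e_j)$ in two ways and using compatibility, we find
\begin{equation}\label{eqn:defect}
\eta_i(n+e_j)-\eta_i(n)=\eta_j(n+e_i)-\eta_j(n)+\zeta_{ij}(n),
\end{equation}
where $\zeta_{ij}(n):=E_j(n+e_i)\eta_i(n)-E_i(n+e_j)\eta_j(n)$. Note that
$\|\zeta_{ij}(n)\|_n\le2\ve(n)\|\eta\|$.

Let $b$ be of type (I) and $j=j(b)$. In the $b$-th component of \eqref{eqn:defect}
the terms with $\eta_j$ vanish. Sum along the ray $n+le_j$, $l\ge0$. The boundary
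term tends to zero, because $\eta_i$ is flat and $h_b$ does not decrease. We get
\begin{equation}\label{eqn:half}
e^{h_b(n)}|\eta_{i,b}(n)|\le2\|\eta\|\sum_{m\in O_L}\ve(m)\le\tfrac12\|\eta\|.
\end{equation}

Let $b$ be of type (II) and $n':=(n_1,\dots,n_i,L,\dots,L)$. Then
$\eta_{i,b}(n')=0$. Each edge $(m,j)$ of $\pi(n)$ between $n'$ and $n$ has $j>i$, so
both $(m,j)$ and $(m+e_i,j)$ belong to the tree. Along these edges the terms with
$\eta_j$ again vanish in the $b$-th component of \eqref{eqn:defect}. Summing from
$n'$ to $n$ gives \eqref{eqn:half} once more. Thus
$\|\eta\|\le\frac12\|\eta\|$, and $\eta=0$.
\end{proof}

\section{Chambers and Stokes Matrices}\label{sec:chambers}

Fix a formal fundamental solution on $U$. We first place an orthant around a given
direction so that the dichotomy of Proposition \ref{prop:orthant} holds, even when
the direction lies on several walls.

\begin{lemma}\label{lem:cone}
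Let $\xi\in U$ be non-critical. There are linearly independent
$v_1,\dots,v_d\in\Z^d$, spanning a closed cone $\bar V\subset U$ with $\xi$ in its
interior $V$, such that each nonzero leading term $\psi=\psi_{ab}$ satisfies one
of the following conditions on $\bar V$:
\begin{center}
{\rm(I)} $\partial_{v_j}\psi>0$ for some $j$;\qquad
{\rm(II)} $\partial_{v_j}\psi<0$ for all $j$.
\end{center}
\end{lemma}
\begin{proof}
Let $u_1,\dots,u_d$ be the vertices of a simplex in $\xi^\perp$ with $0$ in its
interior, and put $v_j:=\xi+\ve u_j$. By homogeneity it suffices to consider the
points $w=\xi+\ve u$ with $u$ in this simplex. Let $\nu\in(0,1]$ be the degree of
$\psi$. Euler's identity gives
\[
\partial_{v_j}\psi(w)=\nu\,\psi(w)+\ve\,d\psi(w)(u_j-u).
\]
If $\psi(\xi)\ne0$, then for small $\ve$ this has the sign of $\psi(\xi)$ for all
$j$. If $\psi(\xi)=0$, then $g:=d\psi(\xi)$ is a nonzero linear form that kills
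$\xi$. Choose $j$ with $g(u_j)$ maximal, so that $g(u_j)>0$. Then
\[
\partial_{v_j}\psi(w)=\ve\,\{g(u_j)-(1-\nu)\,g(u)\}+O(\ve^2)
\ge\ve\,\nu\,g(u_j)+O(\ve^2),
\]
which is positive for small $\ve$. The strict inequalities survive a small
perturbation of the $v_j$. So we may take these vectors rational and then clear
denominators.
\end{proof}

\begin{proposition}\label{prop:local}
If $\xi$ is non-critical, there is an asymptotic solution on the cone $V$ of Lemma
\ref{lem:cone}.
\end{proposition}
\begin{proof}
On a closed subcone of $U$ containing $\bar V$ in its interior choose a function
$T\sim\hat T$. For instance, add up the homogeneous components of $\hat T$,
switching on the $l$-th one only beyond a radius that grows fast enough with $l$.
Then $T$ is invertible at large points and $T^{-1}\sim\hat T^{-1}$.

By Taylor's formula with remainder, the formal expansions of $T(x+w)$ and of
$\Psi(x+w)\Psi(x)^{-1}$ are asymptotic expansions, for each fixed $w\in\Z^d$. For
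the factors $G_a$ we use here that $G_a(x+w')G_a(x)^{-1}$ is bounded for bounded
$w'$, since $\Omega_{a,i}=O(1/|x|)$. Thus \eqref{eqn:formal} gives
\begin{equation}\label{eqn:F}
A(x;w)\,T(x)=T(x+w)\,\Psi(x+w)\,\Psi(x)^{-1}\,(I+F(x;w))
\end{equation}
with $F(\,\cdot\,;w)$ flat. The substitution $y=T\Psi X$ yields the compatible
equations
\[
X(n+v_j)=(I+E_j(n))\,X(n),\qquad E_j:=\Psi^{-1}F(\,\cdot\,;v_j)\,\Psi.
\]
Give each of the $r$ coordinates the function $h_a$ of its block. Since the
$G_a^{\pm1}$ have polynomial growth, $e^{h_b-h_c}(E_j)_{bc}$ is flat.

Restrict to the points $n=\sum l_jv_j$ with all $l_j$ large integers, and fix a
coordinate $a$. We apply Proposition \ref{prop:orthant} to the functions
$h_b-h_a$, whose gradients are $O(\log|n|)$. A difference that vanishes
identically is of type (I). If $\ell_b\ne\ell_a$, then
$\partial_{v_j}(h_b-h_a)=\psi_{ba}(v_j)\log|x|+O(1)$. In the remaining case
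$\partial_{v_j}(h_b-h_a)=\partial_{v_j}\psi_{ba}+o(|x|^{\nu-1})$, where
$\nu=\deg\psi_{ba}$. So the two cases of Lemma \ref{lem:cone} give the types (I)
and (II).

Doing this for every $a$, we get a matrix solution $X$ for which
$e^{h_b-h_a}(X-I)_{ba}$ is flat. Hence $\Psi X\Psi^{-1}-I$ is flat, and
$Y:=T\Psi X$ satisfies $Y\Psi^{-1}\sim\hat T$ at the points considered.

Every lattice point is uniquely of the form $n+w$, with $n\in\sum\Z v_j$ and $w$ in
a fixed finite set of representatives containing $0$. Put $Y(n+w):=A(n;w)Y(n)$.
The relation $A(x;w+w')=A(x+w;w')A(x;w)$ shows that this is a solution of
\eqref{eqn:sys} on $V$. It is asymptotic by \eqref{eqn:F}, because
$\Psi(n+w)\Psi(n)^{-1}$ and its inverse have polynomial growth.
\end{proof}

Any two large lattice points of a closed subcone of $V$ can be joined by a lattice
path that stays near the segment between them. Hence every solution on $V$ is the
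product of the one just constructed and a constant right factor. The ambiguity of
an asymptotic solution is now described as in the theory of Pfaffian systems
\cite{Majima}.

\begin{lemma}\label{lem:stokes}
Let $Y$ be asymptotic on an open cone $V$ without critical points, and let $C$ be a
constant matrix. Then $YC$ is asymptotic on $V$ if and only if $C\in\St(V)$.
\end{lemma}
\begin{proof}
The solution $YC$ is asymptotic if and only if $\Psi(C-I)\Psi^{-1}$ is flat. The
$(a,b)$ block of this matrix is $e^{\Phi_a-\Phi_b}G_a(C-I)_{ab}G_b^{-1}$. It is flat
if and only if $(C-I)_{ab}=0$ or $e^{h_a-h_b}$ is flat. The latter holds if
$\psi_{ab}<0$ on $V$. It fails if $\psi_{ab}$ vanishes identically or is positive
somewhere. A nonzero $\psi_{ab}$ with a zero in $V$ is positive nearby, since its
differential does not vanish there.
\end{proof}

The proof also shows that $\St(V)$ is a group. It is unipotent because the relation
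$\psi_{ab}<0$ is a strict partial order on the blocks.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertions (1) and (2) are Propositions \ref{prop:formal} and \ref{prop:local}.
The walls are smooth because there are no critical points. The functions
$\psi_{ab}$ are built from semialgebraic functions and the real logarithm. By
Wilkie's theorem \cite{Wilkie}, a set defined by such functions has finitely many
connected components, so there are finitely many chambers.

Let $Y$ be an invertible solution on a chamber $W$. By (2) there is a constant $C$
such that $YC$ is asymptotic on some open subcone of $W$. We claim that any such
$YC$ is asymptotic on $W$. The set of $\xi\in W$ near which it is asymptotic is
open. Let $\xi'\in W$ lie in the closure of this set, and let $Y'$ be an asymptotic
solution on a small convex cone $V'\subset W$ around $\xi'$. Write $YC=Y'C'$ with
$C'$ constant. Lemma \ref{lem:stokes} gives $C'\in\St(V'')$ for some open subcone
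$V''$ of $V'$. No $\psi_{ab}$ changes sign on $W$, so $\St(V'')=\St(V')=\St(W)$.
Thus $YC$ is asymptotic on $V'$, and the set is also closed. The claim follows by
connectedness, and it is uniform on closed subcones by compactness.

This proves (3), and Lemma \ref{lem:stokes} gives the uniqueness in (4). Finally,
let $\xi\in U$ be a common boundary point of several chambers. Choose $C$ such that
$YC$ is asymptotic near $\xi$. By the claim it is asymptotic on each of these
chambers.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:array}]
Consider functions on $\Z^d$ modulo those supported on an algebraic hypersurface.
They form a vector space over $\C(x)$, on which the shifts act bijectively. By the
recurrences, the shifts of $f$ span a finite-dimensional subspace. If it is zero,
then $f$ vanishes off a hypersurface and we are done. Otherwise choose a basis
$f(n+w)$, $w\in K$, with $0\in K$. The column $y$ of these functions satisfies a
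contiguous system off the zero set of a nonzero polynomial. Add the real zeros of
its top homogeneous part to $\Sigma$. Then $y$ is a solution on every chamber $W$.

Near each point of $W$ we have $y=Yc$, with $Y$ asymptotic and $c$ constant. On
overlaps the vectors $c$ differ by elements of $\St(W)$. If $c=0$ somewhere, then
$y$ vanishes at all large points of $W$. Otherwise let $J$ be the set of blocks
with $c_a\ne0$ for which $h_a$ is dominant, and let $h$ be this $h_a$. The group
$\St(W)$ changes neither $J$ nor the $c_a$ with $a\in J$. The other blocks
contribute $e^h$ times a flat function. The entry of $y$ with $w=0$ now gives
\eqref{eqn:array}. The last assertion holds because $(Y\Psi^{-1})^{\pm1}$ and
$G_a^{\pm1}$ have polynomial growth.
\end{proof}

\section{Balanced Systems}\label{sec:balanced}

For a balanced system no twist is needed. If the joint spectrum is simple, the
simultaneous diagonalization of the $B_i$ lifts directly, and no unknown
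exceptional set appears.

\begin{lemma}\label{lem:simple}
Let a balanced system be regular near $\xi$, with distinct joint eigenvalues
$\lambda_a(\xi)$. On a conic neighborhood of $\xi$ it has a formal fundamental
solution with
\[
\hat T=T_0+T_{-1}+T_{-2}+\cdots,\qquad
\Psi=\diag\Bigl(g_a\prod_i\lambda_{a,i}^{\,x_i}\Bigr),
\]
where $T_0$ is invertible, $T_\nu$ has degree $\nu$, and $g_a$ is nowhere zero and
homogeneous of a constant degree $\gamma_a\in\C$.
\end{lemma}
\begin{proof}
On a small convex cone an analytic algebraic matrix $T_0$ of degree zero
diagonalizes all $B_i$. We may also assume that for each pair $a\ne b$ there is an
$i$ such that $\lambda_{a,i}-\lambda_{b,i}$ has no zero. Suppose that all $A_j$ have
been made diagonal in degrees greater than $-l$, and let $E_j$ be the off-diagonal
part of $A_j$ in degree $-l$. Then \eqref{eqn:cpb} gives
\[
(\lambda_{a,i}-\lambda_{b,i})\,(E_j)_{ab}=(\lambda_{a,j}-\lambda_{b,j})\,(E_i)_{ab}.
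\]
So there is an analytic $H$ of degree $-l$ with
$(E_j)_{ab}=(\lambda_{a,j}-\lambda_{b,j})H_{ab}$ for all $j$. The change of basis
$I+H$ removes all $E_j$ at once. In the limit the system is diagonal.

Let $c_1,\dots,c_d$ be the entries in one diagonal position. The proof of
Proposition \ref{prop:pp}(2) applies to them, so $\mu_i$ is defined by
\eqref{eqn:mu}. The series $w_i:=\log(c_i/\mu_i)$ have degree at most $-1$ and
satisfy $(S_j-1)w_i=(S_i-1)w_j$. The quotient $\partial_i/(S_i-1)$ is an invertible
power series in $\partial_i$; apply it to $w_i$ and call the result $\omega_i$. Then
$\partial_j\omega_i=\partial_i\omega_j$. By Euler's identity,
$\gamma:=\sum x_i\omega_{i,-1}$ is constant and
\[
\omega_i=\partial_i(\log g+f),\qquad
f:=\sum_{\nu\le-2}\frac1{\nu+1}\sum_jx_j\,\omega_{j,\nu},
\]
where $g$ is homogeneous of degree $\gamma$. Hence $w_i=(S_i-1)(\log g+f)$, and it
remains to absorb $e^f$ into $\hat T$.
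\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
(3) In Lemma \ref{lem:simple} we have $\psi_{ab}=\chi_a-\chi_b$ and
$\partial_i\psi_{ab}=\log|\lambda_{a,i}/\lambda_{b,i}|$. So $\xi$ is non-critical.
Proposition \ref{prop:local} gives \eqref{eqn:balanced} near $\xi$, with
$P=T_0\,\diag(g_a(x/|x|))$.

(2) Assertion (3) applies at each point of $W$ and gives local matrices $C_V$. The
span of the first $a$ columns of $C_V$ consists of the vectors $c$ such that
$e^{-\chi_a}Yc$ has polynomial growth, on $V$ or equally on any open subcone. So
this flag is the same for all $V$, by connectedness. Let $C$ be adapted to it. Then
$C_V^{-1}C$ is upper triangular, and \eqref{eqn:balanced} holds on $V$ with $C$ in
place of $C_V$, once the columns of $P$ are rescaled. With $C$ fixed, formula
\eqref{eqn:balanced} along rational rays determines $\gamma_a$ and $P$. They
therefore agree on overlaps.

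(1) Carry out the construction of Proposition \ref{prop:pp} from a basis in which
the $B_i$ are block diagonal along their joint generalized eigenspaces. The
splitting steps do not alter principal parts. So the vectors $\lambda$ in the
formal solution are the joint eigenvalues of the $B_i$, with their multiplicities.
Let $\sigma_1\le\dots\le\sigma_r$ be the singular values of $Y(n)$. Theorem
\ref{thm:main}(2) now gives
\begin{equation}\label{eqn:sv}
\log\sigma_a(n)=\chi_a(n)+o(|n|)
\end{equation}
near each point of $W\setminus\Sigma$. The matrices $A_i^{\pm1}$ are bounded on $W$,
so $\log\sigma_a$ changes by $O(1)$ in one lattice step. As $\chi_a$ is continuous
and $W\setminus\Sigma$ is dense, \eqref{eqn:sv} holds on $W$.

For a unit vector $c\in F(n)$ we have $|Y(n\pm e_i)\,c|=O(\sigma_k(n))$. Hence the
distance between $F(n)$ and $F(n\pm e_i)$ is
\[
O(\sigma_k(n)/\sigma_{k+1}(n))=\exp\{\chi_k(n)-\chi_{k+1}(n)+o(|n|)\}.
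\]
Summing along a lattice path that follows a ray, we see that $F$ has a limit on that
ray, with the stated error. Two rays of $W$ can be joined by a lattice path of length
$O(\rho)$ that lies in a closed subcone, at distance comparable to $\rho$ from the
origin. Along it $F$ changes by an amount exponentially small in $\rho$. So all rays
have the same limit.
\end{proof}

\begin{remark}\label{rem:examples}
We give two examples.
\begin{enumerate}
\item The field for $\zeta(3)$ displayed in \cite{W} is balanced and regular on the
open positive quadrant. Its principal parts have determinant $1$ and traces
$2+4x_2^2/x_1^2$ and $2+4x_1^2/x_2^2$, and one finds
\[
\chi_2=-\chi_1=2x_1\,\mathrm{arsinh}(x_2/x_1)+2x_2\,\mathrm{arsinh}(x_1/x_2)>0.
\]
So one matrix $B$ serves the whole quadrant. At $v=(1,1)$ the gap $\chi_2-\chi_1$ is
Ap\'ery's rate $8\log(1+\sqrt2)$.
\item The set $\Sigma$ cannot be dropped. Put $b(n):=\binom{n_1}{n_2}$ and
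$f(n):=\sum_{l\le n_2}\binom{n_1}{l}$. On the cone $0<x_2<x_1$ the vectors
${}^t(f,b)$ and ${}^t(2^{n_1},0)$ solve a balanced system of rank two. Its joint
eigenvalues coincide on the ray $x_1=2x_2$. The recessive solution is ${}^t(f,b)$ on
one side of this ray and ${}^t(f-2^{n_1},b)$ on the other, so no single $C$ serves
both sides.
\end{enumerate}
\end{remark}

\section{Concluding Remarks}\label{sec:concluding}

The proof of Theorem \ref{thm:main} uses compatibility three times. It makes the
principal parts commute, which gives the phases. It makes the logarithms of the
shifts commute, which gives the remaining formal data. Finally it forces the defects
in Proposition \ref{prop:orthant} to vanish, which turns sums along different paths
into one solution. The first use is the idea of \cite{EI}; the other two recover the
information that is lost on passing to principal parts.

The walls are in general transcendental, but asymptotic solutions pass through them
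unchanged. A solution that is asymptotic near one wall of a chamber $W$ differs from
one that is asymptotic near another wall by an element of $\St(W)$. These elements are
the Stokes matrices of the system. We have determined their shape but not their
entries. Nor have we described the transition across $\Sigma$, which in Remark
\ref{rem:examples}(2) is given by the error function.

Weinbaum {\sl et al.} \cite{W} also conjecture that the irrationality measure of the
approximations produced by a conservative matrix field varies continuously. That
quantity depends on a rate of convergence and on a height. Theorem \ref{thm:balanced}
controls the rate through the continuous functions $\chi_a$. We prove nothing about
heights, so this second conjecture is not settled here.

\end{document}
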